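\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\ast}{\alpha_{\mathrm{st}}}
\newcommand{\aot}{\alpha_{\mathrm{ot}}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\title[Leafwise lcs structures]{Leafwise locally conformally symplectic
structures and contact deformations of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study locally conformally symplectic structures along the leaves of a
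codimension-one foliation of a closed manifold of dimension at least five.
Under two dynamical conditions on the Lee form, we prove that they exist in
every formal homotopy class and in every leafwise Morse-Novikov class. We deduce
a higher-dimensional version of the linear deformation theorem of Eliashberg and
Thurston: a foliation with expanding holonomy deforms linearly into contact
structures if and only if its tangent bundle admits a complex structure. In
particular, every overtwisted contact structure in these dimensions is a linear
deformation of a foliation with dense leaves.
\end{abstract}

\maketitle

\section*{Introduction}

A closed $1$-form $\vartheta$ twists the exterior derivative into
$d_\vartheta:=d-\vartheta\wedge\cdot\,$, whose cohomology is the
\emph{Morse-Novikov cohomology}. The non-degenerate $d_\vartheta$-closed
$2$-forms are the \emph{locally conformally symplectic} (lcs) forms with
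\emph{Lee form} $\vartheta$. Their cohomological theory, along the whole line of
twists $k\vartheta$, is developed in \cite{AOT}. On a closed almost-symplectic
manifold, lcs forms exist for a suitable multiple of any non-zero integral class
\cite[Theorem 1.8]{EMu}, and in fact for any non-exact $\vartheta$
\cite[Theorem A]{BM}.

A codimension-one foliation $\F=\ker\zeta$ carries a twist of its own. Indeed,
$d\zeta=\vartheta\wedge\zeta$, the form $\vartheta$ is closed along the leaves,
and its integrals measure the linear holonomy. If $d_\vartheta\lambda$ is
non-degenerate on the leaves, then $\zeta+t\lambda$ is a contact form for all
small $t>0$. So exact leafwise lcs forms correspond to \emph{linear
deformations} of $\F$ into contact structures. In dimension three, Y. Eliashberg
and W. Thurston \cite{ET} construct such deformations as soon as every minimal
set has linear holonomy, and they show that taut foliations yield tight
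structures. Extending this theory to higher dimensions is one of the main
motivations for lcs geometry, see the introduction of \cite{BCS}, and see
\cite{AW} for a different approach.

The closest result is due to M. Bertelson and G. Meigniez
\cite[Theorems B and C]{BM}, who obtain linear deformations for a large class of
foliated cobordisms. The concave boundary has to be non-empty, and they point
out that their construction does not seem to reach closed manifolds. Particular
closed examples are constructed by F. Gironella and L. Toussaint \cite{GT}.

In this note, we treat closed manifolds of dimension at least five. We call $\F$
\emph{expanding} if every point is the origin of a leafwise path with holonomy
derivative greater than one; this is a $C^1$-open condition. We prove that
\emph{an expanding foliation deforms linearly into contact structures if and
only if its tangent bundle admits a complex structure}, see Theorem
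\ref{thm:contact}. This follows from an existence $h$-principle for leafwise lcs
forms with a general Lee form, see Theorem \ref{thm:main}.

The proof has two parts. In the first one, we replace the missing concave
boundary by a compact piece of the manifold on which the backward Liouville flow
is complete, see Proposition \ref{prop:core}. Since the holonomy expands, many
overtwisted tubes have to merge in this piece. This is possible because an
overtwisted ball contains arbitrarily many disjoint copies of itself with a
uniform bound on the conformal factor, see Lemma \ref{lem:slices}. In the second
part, we show that one-parameter families of symplectic forms extend over a ball
in the presence of the symplectization of an overtwisted ball, see Theorem
\ref{thm:extension}. Everything rests on the $h$-principle of M. Borman,
Y. Eliashberg and E. Murphy \cite{BEM}, from whom we also take the idea of
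cutting an extension problem into thin layers described by Hamiltonians. The use
of one piece as a source and of another as a sink for the Liouville flow comes
from \cite{BM}; contact contractions are used to build Liouville domains in
\cite{H}.

Finally, we discuss examples: solvmanifolds, products of Oeljeklaus-Toma
manifolds with a circle, and flat circle bundles. We also show that every
overtwisted contact structure in dimension at least five is a linear deformation
of a foliation with dense leaves, see Corollary \ref{cor:minimal}. So tautness
no longer forces tightness. Foliations with a leaf of bounded holonomy are not
covered by our method, see Remark \ref{rmk:limits}.

\section{Lcs structures along a foliation}

All objects are smooth. Let $M$ be a closed connected manifold of dimension
$2n+1$, with $n\geq2$, and let $\F$ be a cooriented foliation of codimension
one. Let $\vartheta$ be a leafwise closed $1$-form. We set
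$d_\vartheta:=d_\F-\vartheta\wedge\cdot$ on leafwise forms, and denote its
cohomology by $H^\bullet_\vartheta(\F)$. A \emph{leafwise lcs form} is a
non-degenerate $d_\vartheta$-closed leafwise $2$-form.

A \emph{foliated chart} is a codimension-zero embedding $P\times I\to M$, with
$I$ an interval, which sends each $P\times\{\tau\}$ into a leaf. If $P$ is
simply-connected, then $\vartheta=d_\F f$ on the chart, and we call $f$ a
\emph{gauge}. In a gauge we represent a form $\lambda$ by $e^{-f}\lambda$; then
$d_\vartheta$ is represented by $d$. A \emph{formal pair} $(\lambda,\sigma)$
consists of a leafwise $1$-form and a non-degenerate leafwise $2$-form. It is
\emph{genuine} on an open set if $\sigma=d_\vartheta\lambda$ there.

A \emph{trap} is a compact transversal interval $I$ together with a family of
leafwise paths $\gamma_\tau$, going from $\tau\in I$ to a point $h(\tau)\in I$,
such that $\int_{\gamma_\tau}\vartheta<0$. By iterating $h$, these integrals can
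be made as negative as we wish. We consider two conditions:
\begin{itemize}
\item[(E)] every point of $M$ is the origin of a leafwise path $\gamma$ with
$\int_\gamma\vartheta>0$;
\item[(T)] every leaf meets the interior of a trap.
\end{itemize}
By compactness and concatenation, (E) means that the integrals of $\vartheta$
along the leafwise paths issuing from any given point are unbounded above.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $2n+1\geq5$, endowed with a
cooriented codimension-one foliation $\F$ and a leafwise closed $1$-form
$\vartheta$ satisfying {\rm(E)} and {\rm(T)}. Then every non-degenerate leafwise
$2$-form $\sigma$ is homotopic, through such forms, to a form
$d_\vartheta\lambda$. Moreover, every class in $H^2_\vartheta(\F)$ contains a
leafwise lcs form homotopic to $\sigma$.
\end{thm}

Now write $T\F=\ker\zeta$ and $d\zeta=\vartheta\wedge\zeta$. The restriction of
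$\vartheta$ to the leaves is closed, and we call it the \emph{holonomy form}.
Measured by $\zeta$, the derivative of the holonomy along $\gamma$ is
$\exp\int_\gamma\vartheta$. So $\F$ is expanding exactly when its holonomy form
satisfies (E). For a $1$-form $\lambda$ on $M$, the forms
$\zeta_t:=\zeta+t\lambda$ satisfy
\begin{equation}\label{eq:linear}
d\zeta_t=\vartheta\wedge\zeta_t+t\,d_\vartheta\lambda,\qquad
\zeta_t\wedge(d\zeta_t)^n=t^n\,\zeta_t\wedge(d_\vartheta\lambda)^n .
\end{equation}
We call $\zeta_t$ a \emph{linear deformation} of $\F$ into contact structures if
$\zeta\wedge(d_\vartheta\lambda)^n$ has no zeroes. In this case $\zeta_t$ is
contact for small $t>0$, and $\ker\zeta_t$ is homotopic to
$(T\F,d_\vartheta\lambda)$ as an almost contact structure.

\begin{thm}\label{thm:contact}
Let $M$ be a closed connected manifold of dimension $2n+1\geq5$, endowed with an
expanding cooriented codimension-one foliation $\F$. Then $\F$ admits a linear
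deformation into contact structures if and only if $T\F$ admits a complex
structure. More precisely, for any non-degenerate leafwise $2$-form $\sigma$,
there is a linear deformation whose contact structures are overtwisted and
homotopic to $(T\F,\sigma)$.
\end{thm}

We prove both theorems in Section \ref{sec:existence}, after some preparation in
Sections \ref{sec:balls} and \ref{sec:horn}. They are linked by the following
lemma.

\begin{lem}\label{lem:traps}
The holonomy form of an expanding foliation satisfies {\rm(T)}.
\end{lem}

\begin{proof}
Fix a vector field on which $\zeta$ equals $1$, and let $I_\delta(x)$ be the
piece of the orbit of $x$ with times in $[-\delta,\delta]$. By (E) and
compactness, there is a small $\delta>0$ with the following property. Every $x$
is joined to some $x'$ by a leafwise path whose inverse holonomy is defined on
$I_\delta(x')$, and maps it into $I_\delta(x)$ with derivative less than $1/4$.
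Starting from any $x_0$, we get a sequence $x_{k+1}:=x_k'$ in its leaf. Choose
$k<m$ with $x_k$ very close to $x_m$. The composite holonomy maps
$I_\delta(x_m)$ into $I_{\delta/4}(x_k)$ with derivative less than $1/4$. The
projection along plaques maps $I_{\delta/4}(x_k)$ into $I_\delta(x_m)$ with
derivative less than $2$. Hence $I_\delta(x_m)$ is a trap.
\end{proof}

\section{Overtwisted contact balls}\label{sec:balls}

Contact structures are cooriented, and so are contact embeddings. The
\emph{factor} of a contact embedding $\varphi$ is the positive function $f$ such
that $\varphi^*\alpha'=f\alpha$. An \emph{almost contact form} in dimension
$2n-1$ is a pair $(\alpha,\varpi)$ such that $\alpha\wedge\varpi^{n-1}$ has no
zeroes; it is genuine where $\varpi=d\alpha$. We recall the following results.
The passage from structures to forms involves only convex choices.

\begin{thm}[{\cite{E}, \cite[Theorem 1.2, Corollary 1.4]{BEM}}]\label{thm:BEM}
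Let $N$ be a connected manifold of odd dimension at least $3$, endowed with an
almost contact form which is genuine outside a compact set and near an
overtwisted disc $D$. Among the almost contact forms which agree with it outside
a compact set and near $D$, the inclusion of the genuine ones is a weak homotopy
equivalence. Moreover, any contact ball embeds into any overtwisted contact
manifold of the same dimension.
\end{thm}

\begin{thm}[{\cite{CMP}, see also \cite[Section 1]{EMu}}]\label{thm:CMP}
If $(N,\alpha)$ is overtwisted, then so is $(N\times\R^2,\alpha+x\,dy-y\,dx)$.
\end{thm}

Let $B$ be the closed unit ball of $\R^{2n-1}$ with the form
$\ast=dz+\sum_i(x_idy_i-y_idx_i)$, and let $\delta_\varepsilon$ be the dilation
such that $\delta_\varepsilon^*\ast=\varepsilon^2\ast$. By
\cite[Theorem 1.2]{BEM}, we can fix an overtwisted contact form $\aot$ on $B$,
and a homotopy of almost contact forms from $\ast$ to $\aot$ supported inside a
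smaller concentric ball $Y_0$. We call it the \emph{twisting homotopy}. We set
$$Y:=(B,\aot),$$
and we fix an overtwisted disc $D\subset\Int Y_0$. To \emph{twist} a contact
structure along a Darboux ball means to replace $\ast$ by $\aot$ there.

\begin{lem}\label{lem:slices}
There is a constant $K_0$ such that, for every $d\geq1$, there are $d$ contact
embeddings $Y\to\Int Y$ with disjoint images and with factors at most $K_0$.
\end{lem}

\begin{proof}
On $\R^3$, take cylindrical coordinates $(u,\phi,z)$, where $u$ is the square of
the radius. On $E:=\R^3\times\R^{2n-4}$, consider the contact form
\begin{equation}\label{eq:E}
\alpha_E:=\cos u\,dz+\sin u\,d\phi+\sum_i(x_idy_i-y_idx_i).
\end{equation}
The disc $\{z=0,\,u\leq\pi\}\subset\R^3$ is overtwisted. By Theorem
\ref{thm:CMP}, the interior of $P:=\{u\leq2\pi,\ |z|\leq1,\ |w|\leq R\}$ is
overtwisted for large $R$, where $w$ is the coordinate on $\R^{2n-4}$.

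For $0<\delta<1/d$, define a diffeomorphism $u\mapsto v(u)$ of $[0,2\pi]$ and a
function $f$ by
$$(\sin v,\ \delta\cos v)=f(u)\,(\sin u,\ \cos u),\qquad f>0.$$
Then $f\leq1$. The maps
$(u,\phi,z,w)\mapsto(v(u),\phi,\delta z+z_k,\sqrt f\,w)$ are contact embeddings
with factor $f$. For suitable constants $z_1,\dots,z_d$, they send $P$ to
disjoint subsets of $P$. We conclude by composing them with two fixed contact
embeddings $Y\to\Int P$ and $P\to\Int Y$, given by Theorem \ref{thm:BEM}.
\end{proof}

Take two copies of $([0,1]\times Y,e^s\aot)$, and join their top faces by a
Weinstein $1$-handle \cite{W} attached outside $Y_0$. The result $W$ is a ball
with corners, endowed with a Liouville form. The Liouville field enters through
two \emph{bottom faces}, which are copies of $Y$, and exits through the
connected \emph{top face} $Y^+=Y\#Y$. A backward trajectory either reaches a
bottom face or stays in $W$ forever.

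\begin{lem}\label{lem:switch}
There is a path of contact embeddings $e_u\colon Y\to\Int Y^+$, $u\in[0,1]$,
such that all backward trajectories from $e_0(Y)$ reach the first bottom face,
and all those from $e_1(Y)$ reach the second one.
\end{lem}

\begin{proof}
Let $\xi$ be the contact structure of $Y^+$. Let $N_i\subset Y^+$ be the
interior of the $i$th top face minus a closed ball containing the attaching
region, and let $D_i\subset N_i$ be the copy of $D$. Move a small Darboux ball
by a contact isotopy $Q_u\colon B\to Y^+$ from $N_1$ to $N_2$, avoiding $D_1$
and $D_2$. Let $\xi_u$ be the twist of $\xi$ along $Q_u$.

By Theorem \ref{thm:BEM} on $N_1$, relative to $D_1$, the twisting homotopy from
$\xi$ to $\xi_0$ can be deformed to a path of contact structures $\xi_{0,v}$
supported in $N_1$. Similarly we get a path $\xi_{1,v}$ from $\xi$ to $\xi_1$
supported in $N_2$. The loop formed by these two paths and by $\xi_u$ is
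formally contractible relative to $D_1$, through the twisting homotopies along
the $Q_u$. By Theorem \ref{thm:BEM} on $\Int Y^+$, it bounds a square of contact
structures $\xi_{u,v}$ with $\xi_{u,0}=\xi$ and $\xi_{u,1}=\xi_u$. Gray
stability in the variable $v$ gives diffeomorphisms $\psi_u$ such that
$\psi_u^*\xi_u=\xi$, with $\psi_0$ supported in $N_1$ and $\psi_1$ supported in
$N_2$. We take $e_u:=\psi_u^{-1}\circ Q_u$.
\end{proof}

\section{Extension of symplectic forms along an overtwisted horn}\label{sec:horn}

In this section there is no foliation and no twist in the differential. Let $X$
be the interior of a boundary connected sum of $\R\times Y$ with a closed
$2n$-ball. We call its open subset $\R\times\Int Y$ the \emph{horn}, and we
denote by $s$ the coordinate on $\R$.

\begin{thm}\label{thm:extension}
Let $\lambda_\tau$ be $1$-forms and $\sigma_\tau$ be non-degenerate $2$-forms on
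$X$, for $\tau\in[0,1]$. Assume that $\lambda_\tau=e^s\aot$ on the horn. Assume
that $\sigma_\tau=d\lambda_\tau$ for $\tau$ near $0$ and $1$, and for all $\tau$
outside a closed ball $Z$ disjoint from the closure of the horn. Then there are
$1$-forms $\lambda'_\tau$, equal to $\lambda_\tau$ outside a compact subset of
$X\times(0,1)$, such that $d\lambda'_\tau$ is symplectic. Moreover,
$d\lambda'_\tau$ is homotopic to $\sigma_\tau$ through families of
non-degenerate forms, with compact support in $X\times(0,1)$.
\end{thm}

We will cut the problem into thin layers, and make the defect in each layer
invariant along a line running from $s=-\infty$ to $s=+\infty$. It then becomes
an extension problem for contact forms. We first need two normal forms.

\subsection{Standard horns and layers}

A form is \emph{cylindrical} if, near $s=\pm\infty$, it is $e^s$ times a
translation-invariant form. A map is cylindrical if it preserves these two ends
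and commutes with translations near them. Families are cylindrical on a common
neighbourhood of the ends. We measure forms by a translation-invariant metric
near the ends, after dividing by $e^s$.

A \emph{standard horn} in a cylindrical symplectic manifold $(X',\Omega)$ of
dimension $2k\geq2$ is a cylindrical embedding
$\Phi\colon\R\times B^{2k-1}\to X'$ such that $\Phi^*\Omega=d(e^t\ast)$. We can
\emph{shrink} it by composing with
$(t,x)\mapsto(t-2\log\varepsilon,\delta_\varepsilon x)$. A \emph{framed line} is
a cylindrical embedded line $\ell$, together with cylindrical linear symplectic
maps $T_{(t,0)}(\R\times B^{2k-1})\to T_{\ell(t)}X'$ sending $\partial_t$ to
$\ell'(t)$. Every cylindrical line can be framed, and framings can be carried
along deformations of $\ell$ and $\Omega$.

\begin{lem}\label{lem:horns}
Consider a family of framed lines $\ell_\tau$, over a compact interval, for
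cylindrical forms $\Omega_\tau$ which are symplectic near $\ell_\tau$. Then it
is the $1$-jet of a family of germs of standard horns along $\R\times\{0\}$. If
such germs are given near a closed set of parameters, they can be kept on that
set.
\end{lem}

\begin{proof}
Choose cylindrical embeddings $\Psi_\tau$ with the prescribed $1$-jets, equal to
the given ones where required. The closed form
$\Psi_\tau^*\Omega_\tau-d(e^t\ast)$ vanishes at the points of $\R\times\{0\}$.
The radial homotopy operator in the $B^{2k-1}$-factor gives a cylindrical
primitive which vanishes there to second order, and which is zero when the form
is. The Moser flow of this primitive gives the correction. It is
translation-invariant near the ends, so it exists on a neighbourhood of uniform
radius.
\end{proof}

After shrinking, these germs become standard horns as thin as we wish. For
$k=n$, we \emph{twist} along a standard horn $\Phi$ by adding
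$\Phi_*(e^t(\aot-\ast))$ to the primitive of $\Omega$. The twisting homotopy
joins the two symplectic forms through the cylindrical non-degenerate forms
$e^t(dt\wedge\alpha+\varpi)$.

Set $\Sigma:=\R\times S^{2n-2}$, and let $r$ be the second coordinate on the
oriented manifold $\Sigma\times[a,b]$. We write $2$-forms as
$\Omega=\eta+dr\wedge\gamma$, where $\eta$ and $\gamma$ are $r$-dependent forms
on $\Sigma$. If $\eta$ has maximal rank, we orient its kernel $R$ so that
$\Omega^n>0$ exactly where $\gamma(R)>0$.

\begin{lem}\label{lem:layer}
Let $\eta$ be a closed cylindrical $2$-form of maximal rank on $\Sigma$, whose
kernel is different from $\R\partial_s$ somewhere on each end. Let $y\in\Sigma$.
Then there are a compact neighbourhood $O$ of $y$, a $C^0$-neighbourhood
$\mathcal N$ of $\eta$, and for each $\Lambda>0$ a number $\delta>0$, with the
following property.

Let $\Omega_\tau=\eta_{r,\tau}+dr\wedge\gamma_{r,\tau}$ be closed cylindrical
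forms on $\Sigma\times[a,b]$, for $\tau$ in a compact interval. Assume that
$b-a<\delta$, $\eta_{r,\tau}\in\mathcal N$ and $|\gamma_{r,\tau}|\leq\Lambda$.
Then there are cylindrical embeddings
$$\Phi_\tau\colon\R_t\times B^{2n-3}_x\times[0,1]_q\times[a,b]_r\longrightarrow
\Sigma\times[a,b],$$
preserving $r$, whose images in each slice contain $O$ in their interior, and
such that
\begin{equation}\label{eq:G}
\Phi_\tau^*\Omega_\tau=d\big(e^t(\ast-G\,dr)\big),\qquad G|_{q=0}=0.
\end{equation}
The function $G$ is independent of $t$ near each end, and $\Omega_\tau^n>0$
exactly where $\partial_qG>0$.
\end{lem}

\begin{proof}
Since $\dim\Sigma\geq3$, general position gives a cylindrical embedded line
through $y$ which is nowhere tangent to $R$. Enclose it in a thin cylindrical
hypersurface transverse to $R$; there $\eta$ is symplectic. Lemma
\ref{lem:horns} and the flow of $R$ give cylindrical coordinates $(t,x,q)$, on a
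uniform neighbourhood of $\R\times B^{2n-3}\times[0,1]$, in which
$\eta=\omega:=d(e^t\ast)$, the field $\partial_q$ spans $R$ positively, and $y$
is an interior point. Let $O$ be a small neighbourhood of $y$.

We correct these coordinates in three moves. First, on $\{q=0,\,r=a\}$, the
Moser flow associated with the radial primitive of $\eta_{a,\tau}-\omega$
restores the form $\omega$. Second, we extend over $\{q=0\}$ by flowing along
the kernel of the restriction of $\Omega_\tau$ to this hypersurface, normalized
by $dr=1$. Third, we extend in each slice by flowing along the kernel of
$\eta_{r,\tau}$, normalized by $dq=1$. The first and the third move change the
coordinates by a $C^0$-small amount when $\mathcal N$ is small. The second one
displaces $(t,x)$ by at most a constant times $\Lambda\delta$. So the moves are
well defined, and the image contains $O$ by a degree argument. They are all
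translation-invariant near the ends.

A closed form is invariant along its kernel. Hence
$\Phi_\tau^*\Omega_\tau=\omega+dr\wedge\gamma'$, where $\gamma'$ is closed on
each slice and restricts to zero on $\{q=0\}$. So $\gamma'=d(e^tG)$ on the
slices, with $e^tG:=\int_0^q\gamma'(\partial_q)\,dq$. This gives \eqref{eq:G},
and $\gamma'(\partial_q)=e^t\partial_qG$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:extension}}

The manifold $X^*:=X\setminus(\R\times Y_0)$ is connected and simply-connected.
Take the product of $\R$ with a closed spherical shell in $\Int Y\setminus Y_0$.
After moving it by a compactly supported diffeomorphism of $X^*$, we get a
cylindrical copy of $\Sigma\times[0,1]$ in $X^*$ which contains $Z$ in its
interior. We orient it by $\sigma_\tau$. The form $\aot$ does not vanish
identically on a hypersurface, so the hypothesis on the ends in Lemma
\ref{lem:layer} holds for all slices.

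Until the last step, we allow modifications which are cylindrical instead of
compactly supported. Near $s=\pm\infty$, the $1$-forms that we add will be $e^s$
times forms with compact support in $\Int Y\setminus D$. Nothing is changed for
$\tau$ near $0$ and $1$. We keep the names $\lambda$, $\Omega:=d\lambda$ and
$\sigma$ for the modified families.

\medskip\noindent\emph{Step 1: maximal rank on the slices.}
Exact $2$-forms of maximal rank on an odd-dimensional manifold satisfy the
parametric and relative $h$-principle, by convex integration \cite{McD}, see
also \cite{EMi}. That is, a family of $2$-forms of maximal rank, which equals
$d\beta$ near a closed set, is homotopic relative to that set to a family
$d\beta'$ of maximal rank, with $\beta'=\beta$ near the set. We apply this to
the restrictions of $\sigma$ and $\lambda$ to the slices $\Sigma\times\{r\}$,
with parameters $(r,\tau)$. The condition $\mu(R)>0$ is convex, so the homotopy
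lifts to a homotopy of $\sigma$. After a compactly supported modification, we
have
$$\Omega=\eta+dr\wedge\gamma,\qquad \sigma=\eta+dr\wedge\mu,\qquad \mu(R)>0,$$
where $\eta$ has maximal rank and $\kappa:=\gamma-\mu$ has compact support in
$\Sigma\times(0,1)\times(0,1)$.

We say that such a $\sigma$ is \emph{adapted} to $\Omega$. Adapted forms make up
a convex set. So, as long as we deform $\Omega$ through forms of maximal rank on
the slices, $\sigma$ follows by a homotopy.

\medskip\noindent\emph{Step 2: localization of the defect.}
Apply Lemma \ref{lem:layer} at each point $(y,r,\tau)$ of $\supp\kappa$. By
compactness, we can cover $\supp\kappa$ by the interiors of finitely many sets
$O_j\times I_j\times J_j$, for $j=1,\dots,m$. Here $I_j,J_j\subset(0,1)$ are
compact intervals, and $\eta_{r,\tau}$ lies in the interior of the neighbourhood
$\mathcal N_j$ attached to $O_j$ for $(r,\tau)\in I_j\times J_j$. Let $\chi_j$
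be a subordinate partition of unity on $\supp\kappa$.

Choose $1$-periodic functions $p_j\geq0$ of mean $1$, supported in
$\big(\frac{j-1}m,\frac jm\big)+\Z$, and let $P_j$ be a periodic primitive of
$p_j-1$. For a large integer $N$, add to $\lambda$ the form
$$\frac1N\sum_jP_j(Nr)\,\chi_j\kappa .$$
This changes $\eta$ by $O(1/N)$, and replaces $\gamma$ by
$$\mu+\sum_jp_j(Nr)\,\chi_j\kappa+O(1/N).$$
So the rank on the slices stays maximal along the linear homotopy, and
$\Omega^n>0$ wherever the sum vanishes. Cut $\Sigma\times[0,1]$ into
\emph{layers} of width $1/(mN)$. In each layer only one $p_j$ is non-zero. The
\emph{defect} $\{\Omega^n\leq0\}$ in this layer is then a compact subset of its
interior, lying over $O_j$ and over $\Int J_j$. The new $\gamma$ is bounded
independently of $N$. Hence, for large $N$, Lemma \ref{lem:layer} applies with
$\tau\in J_j$ to every layer with non-empty defect.

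\medskip\noindent\emph{Step 3: making the defect invariant.}
Fix such a layer $\Sigma\times[a,b]$, set $J:=J_j$, and use the coordinates of
\eqref{eq:G}. Write $w=(x,r,\tau)$. Choose compact boxes
$\Delta''\times J''\subset\Delta\times J'\subset B^{2n-3}\times[a,b]\times J$,
each in the interior of the next one, such that $\partial_qG>0$ whenever
$w\notin\Int(\Delta''\times J'')$. Note that $\partial_qG>0$ also near $q=0$ and
$q=1$. The function
$$\underline G(w):=\min_{t\in\R}G(t,x,1,r,\tau)$$
is continuous, since $G$ is independent of $t$ near the ends. It is positive
outside $\Int(\Delta''\times J'')$; fix $\varepsilon>0$ such that
$\varepsilon<\underline G$ there. Choose $\psi\geq0$, with support in
$\Int\Delta$, such that $\psi>\varepsilon-\underline G$ on $\Delta''\times J''$.

Let $\rho_1(q)$ and $\rho_2(q)$ be non-decreasing functions going from $0$ to
$1$, whose derivatives are supported in $(\frac13,\frac12)$ and
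$(\frac12,\frac23)$ respectively. Set
$$
g^u:=\begin{cases}
\varepsilon q-u\psi\rho_1+u\psi\rho_2 & \text{for } 0\leq u\leq1,\\
\varepsilon q-\psi\rho_1+(2-u)\psi\rho_2 & \text{for } 1\leq u\leq2 .
\end{cases}
$$
Choose $u\colon J\to[0,2]$ with support in $\Int J'$, equal to $2$ on $J''$, and
flat wherever it equals $1$. Then $g^{u(\tau)}>0$ at $q=\frac13$, and
$g^{u(\tau)}<\underline G$ at $q=\frac23$. So there is a function $G'$,
independent of $t$ near the ends, such that:
\begin{itemize}
\item $G'=g^{u(\tau)}$ near $\{\frac13\leq q\leq\frac23\}$;
\item $G'=G$ near $q=0$ and $q=1$;
\item $\partial_qG'>0$ for $q\notin(\frac13,\frac23)$.
\end{itemize}
Indeed, these conditions are convex and can be met locally in $(t,w)$. Let
$\chi(w)$ be a cut-off function equal to $1$ near $\Delta\times J'$, and replace
$G$ by $G'':=\chi G'+(1-\chi)G$. This amounts to adding
$\Phi_*(e^t(G-G'')\,dr)$ to $\lambda$, which does not change $\eta$. Where
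$\chi\neq1$, both $G$ and $G'$ are strictly increasing in $q$, and so is $G''$.

Now the defect of the layer lies in $\R\times Y'$, where
$Y':=\Delta\times[\frac13,\frac23]$, and over $\Int J'$. There we have
$\Omega=d(e^t\alpha^{u(\tau)})$, with $\alpha^u:=\ast-g^u\,dr$. We take as
adapted form $\sigma:=\Omega$ outside these regions, and
$\sigma:=e^t(dt\wedge\alpha^u+\varpi^u)$ inside them, where
$$\varpi^u:=d\alpha^u+\min(u,1)\,\psi\rho_1'\,dr\wedge dq .$$
The almost contact forms $a^u:=(\alpha^u,\varpi^u)$ on $Y'$ have the following
properties:
\begin{itemize}
\item[(i)] $a^0$ is genuine, and all $a^u$ are genuine outside a compact subset
of the interior of the lower half $Y'_-:=\Delta\times[\frac13,\frac12]$;
\item[(ii)] for $u\in[0,1]$, they are independent of $u$ near $\partial Y'$;
\item[(iii)] for $u\in[1,2]$, they are independent of $u$ on $Y'_-$;
\item[(iv)] they are genuine and independent of $u$ over
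$\Delta\setminus\supp\psi$.
\end{itemize}

\medskip\noindent\emph{Step 4: bringing an overtwisted disc into each layer.}
Choose $\delta'>0$ such that nothing has been modified for
$\tau\notin(\delta',1-\delta')$, the family is genuine there, and all the $J_j$
lie in $(\delta',1-\delta')$. In each layer treated above, choose a small
Darboux ball for the contact form in $\Int Y'_-$, over
$\Delta\setminus\supp\psi$. Its product with $\R$ gives a standard horn for
$\tau$ near $J'$. For $\tau\notin J'$ the layer is symplectic. So we can
continue the associated framed line inside the layer over all of
$[\delta',1-\delta']$.

Next, over $[\frac{\delta'}2,\delta']$ and $[1-\delta',1-\frac{\delta'}2]$, we
deform these finitely many framed lines to \emph{straight} ones. By this we mean
disjoint lines $\R\times\{y_i\}$, with $y_i\in\Int Y\setminus Y_0$, and with
translation-invariant framings. The lines are homotopic to straight ones because
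$X^*$ is simply-connected and $\Int Y\setminus Y_0$ is connected. The homotopy
can be made an isotopy by general position, since $2n\geq4$. A framing of a
straight line is a path in a connected group, constant near the ends and with
free end values. Hence it can be deformed to a constant one. For the remaining
values of $\tau$, we keep the lines straight.

By Lemma \ref{lem:horns}, after shrinking, we get disjoint standard horns in
$X^*$ for all $\tau\in[0,1]$. Over $J'$, the horn of a given layer comes from a
fixed Darboux ball in $Y'_-$. For $\tau\notin(\frac{\delta'}2,1-\frac{\delta'}2)$,
the horns come from fixed Darboux balls in $Y$. We twist $\lambda$ and $\sigma$
along all these horns for $\tau\in[\frac{\delta'}2,1-\frac{\delta'}2]$. On the
two remaining intervals, we run the twisting homotopy, so that nothing changes
near $\tau=0$ and $\tau=1$. The new $\sigma$ is homotopic to the old one.

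On each of these two intervals, the modification is described by a path of
almost contact forms on $Y$ with genuine end points. It is constant near $D$ and
near $\partial Y$. By Theorem \ref{thm:BEM}, we deform it to a genuine path,
relative to its end points. Then the family is genuine on both intervals.

\medskip\noindent\emph{Step 5: filling.}
In each layer, the twisted forms, still denoted $a^u$, satisfy (i)--(iii), and
they contain a fixed overtwisted disc in $Y'_-$. We apply Theorem \ref{thm:BEM}
twice, relative to this disc. First, we deform $a^1$ to a genuine form by a
homotopy supported in $\Int Y'_-$. By (i) and (iii), the same homotopy makes
$a^u$ genuine for all $u\in[1,2]$. Second, by (ii), the path $a^u$ for
$u\in[0,1]$, followed by this homotopy, is constant near $\partial Y'$ and has
genuine end points. We deform it to a genuine path, relative to its end points.

We obtain contact forms $\tilde\alpha^u$, for $u\in[0,2]$, which we may take
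stationary near $u=0$ and $u=1$. They are homotopic to $a^u$ relative to
$\partial Y'$ and to $u=0$. Add
$\Phi_*(e^t(\tilde\alpha^{u(\tau)}-\alpha^{u(\tau)}))$ to $\lambda$, where
$\alpha^u$ now denotes the twisted $1$-form. After doing so in all layers,
$d\lambda_\tau$ is symplectic on $X$ for every $\tau$. It is joined to the
original $\sigma_\tau$ by a cylindrical homotopy.

\medskip\noindent\emph{Step 6: restoring the ends.}
Near $s=+\infty$ we have $\lambda_\tau=e^s\alpha_\tau^+$. Here $\alpha^+_\tau$
is a loop of contact forms on $Y$ based at $\aot$, constant near $D$ and
$\partial Y$. The cylindrical homotopy contracts this loop through almost
contact forms. By Theorem \ref{thm:BEM}, this contraction is homotopic, relative
to the boundary, to a contraction through contact forms $\alpha^+_{\tau,v}$,
where $v\in[0,1]$. Far out on the end, replace $\lambda_\tau$ by
$e^s\alpha^+_{\tau,v(s)}$, where $v(s)$ goes from $0$ to $1$. Its differential
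is
$$e^s\big(ds\wedge(\alpha^+_{\tau,v}+v'\,\partial_v\alpha^+_{\tau,v})
+d\alpha^+_{\tau,v}\big),$$
which is symplectic if $v'$ is small enough. We do the same near $s=-\infty$.
The modification now has compact support. The homotopies between the formal and
the genuine contractions allow us to cut off the cylindrical homotopy as well.
This completes the proof. \qed

\section{Existence of leafwise lcs structures}\label{sec:existence}

\subsection{Overtwisted horns in every leaf}

\begin{prop}\label{prop:core}
Let $M$, $\F$, $\vartheta$ and $\sigma$ be as in Theorem \ref{thm:main}. After a
homotopy of $\sigma$, there are a compact set $A\subset M$, a formal pair
$(\lambda,\sigma)$ genuine near $A$, and finitely many injective immersions
$$H_b\colon\R\times Y\times I_b\to A,$$
with disjoint images and sending each $\R\times Y\times\{\tau\}$ into a leaf,
such that:
\begin{enumerate}
\item in a suitable gauge, $H_b^*\lambda=e^s\aot$;
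\item every point of $M\setminus A$ is joined to some $H_b(s,y,\tau)$, with
$y\in\partial Y$ and $\tau\in\Int I_b$, by a leafwise arc which meets $A$ only
at its end point; near this point, $A$ is the image under $H_b$ of a
neighbourhood of $(s,y,\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of the paths.}
Let $\T$ be a finite disjoint union of compact transversal intervals whose
interiors meet every leaf. Let $K$ be the product of $K_0$ and an upper bound
for the factors of the $e_u$ in Lemma \ref{lem:switch}. By compactness, every
point of $M$ is joined to $\Int\T$ by a leafwise path on which the integral of
$\vartheta$ is uniformly bounded. So, by (E), we can cover $\T$ by the relative
interiors of finitely many compact intervals $I_a$, each with a family of
leafwise paths $\gamma_{a,\tau}$ from $\tau\in I_a$ to $g_a(\tau)\in\Int\T$,
such that
\begin{equation}\label{eq:gain}
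\int_{\gamma_{a,\tau}}\vartheta>\log K .
\end{equation}
We may assume that the $I_a$ are coloured $1$ and $2$ in such a way that
intervals of the same colour are disjoint. Choose $u\colon\T\to[0,1]$ such that
the intervals of colour $1$ cover $\{u\neq1\}$, and those of colour $2$ cover
$\{u\neq0\}$.

By (T), there are finitely many traps $(I_c,h_c)$ whose interiors meet every
leaf. After pushing them along the leaves, they are disjoint from each other and
from $\T$. Choose finitely many compact intervals $I_b\subset\Int\T$, whose
interiors meet every leaf, each with a family of leafwise paths ending in the
interior of a trap $I_{c(b)}$.

Only now we apply Lemma \ref{lem:slices}. It gives contact embeddings
$\varphi_a,\varphi_b\colon Y\to\Int Y$, one for each index, with disjoint images
and factors at most $K_0$. We also fix contact embeddings
$\psi,\psi_b\colon Y\to\Int Y$ with disjoint images.

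\smallskip\noindent\emph{Vertices and edges.}
The \emph{vertices} are $W\times\T$, with the Liouville form of $W$, and the
blocks $[0,1]\times Y\times I_c$, with the form $Ne^s\aot$ for a large constant
$N$. We think of each vertex as a thin foliated neighbourhood of its
transversal, in the gauge which vanishes on the transversal.

An \emph{edge} is determined by the following data, depending on a parameter in
a compact interval: a leafwise path from the transversal of a first vertex to
that of a second one, with $\vartheta$-integral $\theta$; a contact embedding of
$Y$ into the top face of the first vertex, with factor $f_-$; a contact
embedding of $Y$ into a bottom face of the second vertex, with factor $f_+$. In
the gauge of the first vertex, continued along the path, the form of the second
vertex is multiplied by $e^{-\theta}$. So, provided that
\begin{equation}\label{eq:edge}
f_-<e^{-\theta}f_+ ,
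\end{equation}
we can glue the region $\{\log f_-\leq s\leq\log f_+-\theta\}$, with the form
$e^s\aot$, to the two faces by means of the Liouville flow. We attach three
kinds of edges.
\begin{itemize}
\item For $\tau\in I_a$, an edge follows $\gamma_{a,\tau}$ backwards. It starts
at $e_{u(g_a(\tau))}\circ\varphi_a$, over $g_a(\tau)$. It ends at the whole
bottom face of $W$ of the colour of $I_a$, over $\tau$. Here $f_-\leq K$ and
$f_+=1$, so \eqref{eq:edge} follows from \eqref{eq:gain}.
\item For $\tau\in I_c$, an edge follows the path of the trap. It starts at the
whole top face over $\tau$, and ends at $\psi$ over $h_c(\tau)$. Condition
\eqref{eq:edge} holds, independently of $N$, after replacing the trap by an
iterate.
\item For $\tau\in I_b$, an edge, called a \emph{connector}, starts at
$e_{u(\tau)}\circ\varphi_b$ and ends at $\psi_b$ in the vertex over $I_{c(b)}$.
Condition \eqref{eq:edge} holds for large $N$.
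\end{itemize}
All the attaching discs are disjoint.

\smallskip\noindent\emph{Embedding.}
We embed the vertices in disjoint foliated charts around their transversals,
compatibly with the orientation given by $\sigma$. Near its ends, we make each
path radial in these charts, in the direction of the centre of its attaching
disc. The paths of an edge sweep out a rectangle. Pairs of points of these
rectangles which lie on a common plaque depend on three parameters, and
$3<2n$. So, after a generic leafwise perturbation, the rectangles are embedded,
disjoint, and miss the transversals away from their ends. Shrink the vertices
radially, and thicken the rectangles in the leaves to tubes which widen to the
attaching discs. The only obstruction to matching the two discs is the
orientation, and it vanishes.

Let $A$ be the union of the vertices and edges. Performing the construction with
slightly larger blocks, we get a form $\lambda$ with $d_\vartheta\lambda$
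non-degenerate near $A$. Vertices, edges and attaching regions are contractible,
so $A$ has the homotopy type of a graph. Since $SO(2n)/U(n)$ is
simply-connected, $\sigma$ is homotopic to $d_\vartheta\lambda$ near $A$. We
extend this homotopy, and $\lambda$, to $M$.

\smallskip\noindent\emph{The horns.}
The Liouville field, defined by $\iota_V d_\vartheta\lambda=\lambda$, does not
depend on the gauge. Consider a trajectory through a connector. Forwards, it
enters the vertex of a trap, and then stays in this vertex and its loop edge
forever, because $h_c(I_c)\subset I_c$. Backwards, it enters $W\times\T$ at a
point of $e_{u(\tau)}(Y)$. Then either it stays there forever, or it reaches a
bottom face. By Lemma \ref{lem:switch} and the choice of $u$, an edge is
attached to that face over $\tau$. This edge leads back to a point of
$e_{u(\tau')}(Y)$, with $\tau'=g_a(\tau)$, and the argument repeats.

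So the trajectory is complete, stays in $A$, and crosses a connector exactly
once. Hence the flow extends the coordinates of the connectors to injective
immersions $H_b$ with disjoint images. Property (1) holds because, in any gauge,
the flow multiplies $\lambda$ by the exponential of the time.

Finally, let $L$ be a leaf. Then $A\cap L$ is a locally finite union of balls
glued along disjoint discs in their boundaries. A sphere $S^{2n-1}$ minus
finitely many disjoint discs is connected, so every component of $A\cap L$ has
connected boundary. A path which crosses $A$ can therefore be diverted along
this boundary and pushed off it, and $L\setminus A$ is connected. The leaf $L$
contains a slice of a connector over a point of $\Int I_b$, and the lateral
boundary of this slice gives (2).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from Proposition \ref{prop:core}. Let $C_0$ be a compact neighbourhood of
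$A$ near which the pair is genuine. For each $x\notin\Int C_0$, choose an
embedded arc as in (2). Choose a foliated chart along it, so thin that it meets
$A$ only near the end point, with transversal parameter in a subinterval of
$I_b$. In this chart, take a small round ball centred at $x$ and disjoint from
$A$, which the arc leaves radially. We can select finitely many such balls
$Q_1,\dots,Q_m$ whose concentric halves $Q_i'$ cover $M\setminus\Int C_0$.

Choose contact embeddings $\varphi_0,\dots,\varphi_m\colon Y\to\Int Y$ with
disjoint images. Restrict the $H_b$ associated with $Q_i$ to
$\R\times\varphi_i(Y)$. After a shift of $s$, this gives a family of horns
$H_i'$ on which $\lambda=e^s\aot$. We define $H_0'$ in the same way, from any
$H_b$. Prolong the $i$th arc inside a cross-section of $H_b$ up to the boundary
of $H'_i$, avoiding the other $H_j'$.

Set $C_i:=C_{i-1}\cup Q_i'$. We show by induction that the pair can be made
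genuine near $C_i$, without changing it on $H_0'$ and on the $H'_j$ with $j>i$.
Work in a gauge on the $i$th chart. Let us call \emph{poles} the two points at
which $\partial Q_i$ is tangent to the plaques. If a pole is not in $C_{i-1}$,
we make the pair genuine near it: we choose $\lambda$ with
$d\lambda=\sigma$ at that point, and deform $\sigma$ linearly. Let
$[\tau_-,\tau_+]$ be a parameter interval stopping just short of the poles. We
take it so large that the pair is genuine near the slices of $Q_i$ for $\tau$
close to $\tau_\pm$, and that it contains all the parameters of $Q_i'$.

For $\tau\in[\tau_-,\tau_+]$, let $P_\tau$ be the union of the arc and of the
sphere which bounds the slice of $Q_i$. It is a polyhedron of positive
codimension in the plaque. We apply the parametric and relative holonomic
approximation theorem \cite[Chapter 3]{EMi} to a field of $1$-jets with value
$\lambda$ and formal differential $\sigma$. It gives $C^0$-small isotopies
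$h_\tau$ of the plaques, and $1$-forms near $h_\tau(P_\tau)$ whose differentials
are $C^0$-close to $\sigma$. Nothing is changed near $C_{i-1}$ and near the
poles. After a linear homotopy of $\sigma$, the pair is genuine near
$h_\tau(P_\tau)$ too.

Now take the interior of the horn $H_i'$, together with a thin neighbourhood of
the image under $h_\tau$ of the arc and of the slice of $Q_i$. This is a family
of embeddings of the manifold $X$ of Section \ref{sec:horn} into the leaves,
parametrized by $[\tau_-,\tau_+]$. Its image contains $Q_i'$ and avoids the
other horns. Since $X$ is simply-connected, the gauge of $H_i'$ extends over it.
Theorem \ref{thm:extension} then makes the pair genuine on the whole image, by a
modification with compact support in $X\times(\tau_-,\tau_+)$. This proves the
inductive step.

Since $C_m=M$, we obtain a non-degenerate form $d_\vartheta\lambda$ homotopic to
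$\sigma$. Finally, if $\Omega_0$ represents a given class in
$H^2_\vartheta(\F)$, then $\Omega_0+k\,d_\vartheta\lambda$ has the required
properties for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contact}]
A linear deformation gives a non-degenerate form on $T\F$, hence a complex
structure. Conversely, by Lemma \ref{lem:traps}, we can apply Theorem
\ref{thm:main} to the holonomy form. By \eqref{eq:linear}, any extension of the
resulting $\lambda$ to a $1$-form on $M$ gives a linear deformation in the class
of $(T\F,\sigma)$. It remains to prove overtwistedness.

We first claim that, for large $P$, the interior of
$$Y\times\{P^{-1}\leq p\leq P,\ |\tau|\leq P\},\qquad\text{with the form }\
\aot+p\,d\tau,$$
is overtwisted. By Theorem \ref{thm:CMP}, the product of $(E,\alpha_E)$ in
\eqref{eq:E} with a large disc is overtwisted. The Reeb field
$\cos u\,\partial_z+\sin u\,\partial_\phi$ of $\alpha_E$ is complete. So adding
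an exact form to $x\,dy-y\,dx$ does not change this product up to
contactomorphism, and we can replace $x\,dy-y\,dx$ by $(2x+p_0)\,dy$ for any
$p_0$. Hence $\alpha_E+p\,d\tau$ has an overtwisted disc in $E'\times\{p>0\}$,
for some compact ball $E'\subset E$. By Theorem \ref{thm:BEM}, there is a
contact embedding $\varphi\colon E'\to\Int Y$, with some factor $f$. Then
$(y,p,\tau)\mapsto(\varphi(y),fp,\tau)$ is a contact embedding, and the claim
follows.

The family of horns $H_0'$ has not been modified. Choose the transversal
coordinate $\tau$ on it so that $\tau=0$ is an interior value and, in its gauge,
$\zeta=d\tau$. Extend $\lambda$ to $M$ so that it has no $d\tau$-component on
$\{0\leq s\leq2\log P\}$. There
$$\ker\zeta_t=\ker(d\tau+te^s\aot)=\ker(\aot+p'\,d\tau'),\qquad
p':=Pe^{-s},\quad \tau':=\frac{\tau}{tP}.$$
For small $t$, the coordinates $(p',\tau')$ cover the rectangle of the claim. So
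$\ker\zeta_t$ is overtwisted.
\end{proof}

\subsection{Further remarks}

\begin{rmk}[dependence on the weight]
Let $\vartheta$ be the holonomy form of an expanding foliation. Theorem
\ref{thm:main} applies to $k\vartheta$ for every $k>0$. For $k=-1/n$, condition
(E) still holds, by Lemma \ref{lem:traps}. However,
$$\zeta\wedge(d_{k\vartheta}\lambda)^n=
-d\big(\zeta\wedge\lambda\wedge(d_{k\vartheta}\lambda)^{n-1}\big),$$
so no $d_{k\vartheta}\lambda$ is non-degenerate on the leaves. Hence (T) cannot
be omitted. In the same way, a foliation defined by a closed form has no linear
deformation, so Theorem \ref{thm:contact} needs some hypothesis on the holonomy.
For the product foliation of a manifold times a circle, with $\vartheta$ pulled
back from the manifold, (E) and (T) say that $\vartheta$ is not exact. We then
recover \cite[Theorem A]{BM} in dimension at least four.
\end{rmk}

\begin{rmk}[what is left open]\label{rmk:limits}
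In dimension three, it is enough that every minimal set has linear holonomy. We
do not know whether this weaker hypothesis suffices in higher dimensions: our
proof uses (E) in an essential way to build the negative ends of the horns. We
also do not address the existence of tight linear deformations.
\end{rmk}

\section{Examples}

\subsection{Solvmanifolds and Oeljeklaus-Toma manifolds}
A foliation is expanding as soon as its holonomy form is positive on some
leafwise vector field.

Let $A\in\mathrm{SL}(2n;\Z)$, with $n\geq2$, have a positive eigenvalue
$\mu\neq1$. Let $dx$ be a constant $1$-form on $T^{2n}$ such that
$A^*dx=\mu\,dx$. On the mapping torus of $A$, the form $\zeta=\mu^{-s}dx$
defines a foliation with holonomy form $-\log\mu\,ds$, and $\partial_s$ is
tangent to it. Its tangent bundle is orientable and pulled back from the circle,
hence trivial. So it deforms linearly into contact structures, with no condition
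on the other eigenvalues.

Let $X$ be an Oeljeklaus-Toma manifold \cite{OT}, for instance an Inoue surface
of type $S^0$. It is a quotient of $\mathbb H^s\times\C^t$, and the group acts
on the first coordinate $x_1+\sqrt{-1}\,y_1$ by real affine maps. The form
$\zeta=dx_1/y_1$ defines a foliation $\F$ of $X\times S^1$ with holonomy form
$-dy_1/y_1$, and $y_1\partial_{y_1}$ is tangent to it. Moreover, $T\F$ is
isomorphic to the pull-back of $TX$. So Theorem \ref{thm:contact} applies to
$\F$.

\subsection{Flat circle bundles}\label{sec:flat}
Let the free group $F_2$ act on $S^1$, with one generator acting as an
irrational rotation, and the other as an orientation-preserving diffeomorphism
which is not a rotation. Every point can be rotated into the open set where the
second generator has derivative greater than one. So every suspension of this
action is expanding. Its circle bundle is pulled back from a graph, hence
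trivial. The contact structures of Theorem \ref{thm:contact} are close to the
foliation, and we get the following.

\begin{cor}
Let $X$ be a closed connected almost-complex manifold of dimension at least
four, whose fundamental group surjects onto $F_2$. Then $X\times S^1$ carries a
contact structure transverse to the circles, which is a linear deformation of a
flat connection.
\end{cor}

\subsection{Foliations with dense leaves}
We use two results on foliations. First, every cooriented smooth Haefliger
structure of codimension one on a $2$-complex is null-homotopic \cite{Ma,Th}.
Second, let $V$ be a compact connected manifold of dimension at least four,
endowed with a cooriented Haefliger structure of codimension one and a
cooriented hyperplane field. Assume that, near $\partial V$, both come from the
same foliation transverse to $\partial V$. Then this foliation extends to a
foliation of $V$ with dense leaves, whose tangent field is homotopic to the
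given one relative to $\partial V$ \cite[Theorem A]{Me}.

\begin{cor}\label{cor:minimal}
Let $M$ be a closed connected manifold of dimension $2n+1\geq5$. Then every
cooriented overtwisted contact structure $\xi$ on $M$ is isotopic to a linear
deformation of a foliation with dense leaves.
\end{cor}

\begin{proof}
Let $H$ be a regular neighbourhood in $\R^{2n}$ of a wedge of two circles. Embed
$N:=H\times S^1$ in a ball of $M$, and foliate it by the suspension of the
action in Section \ref{sec:flat}. Since $N$ has the homotopy type of a
$2$-complex, the Haefliger structure of this foliation extends over $M$. Since
$S^{2n}$ is $3$-connected, its tangent field extends to a hyperplane field
homotopic to $\xi$.

Apply \cite[Theorem A]{Me} to $M\setminus\Int N$. We get a foliation $\F$ of $M$
with $T\F$ homotopic to $\xi$. Every leaf of $M\setminus\Int N$ is dense there,
so it reaches $\partial N$. Every leaf of $N$ is dense in $N$ and meets
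$\partial N$. Hence $\F$ has dense leaves and is expanding. Carry the conformal
symplectic structure of $\xi$ along the homotopy, and apply Theorem
\ref{thm:contact}. We get overtwisted contact structures homotopic to $\xi$ as
almost contact structures. They are isotopic to $\xi$ by
\cite[Corollary 1.3]{BEM}.
\end{proof}

\end{document}
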